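\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{contribution}{Contribution}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\hp}{\hat\pi}
\newcommand{\tO}{\tilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dif}{\mathrm d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}

\title{Local regeneration and perfect simulation of log-concave distributions with $\tO(d^{1/4})$ queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a strongly log-concave distribution on $\R^d$ with condition number $\kappa$ can be sampled exactly with $(\kappa\log d)^{O(1)}d^{1/4}$ expected evaluations of its potential and gradient. No warm start, normalizing constant or bound on third derivatives is needed. The construction starts from a Restore process whose regeneration density is the target itself, with each regeneration carried out by a small change of velocity. We prove that the process preserves the target, and that two copies driven by the same noise come together outside events of exponentially small probability. We then show how to turn these two properties into a perfect sampler, although no minorization condition is available.
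\end{abstract}

\section{Introduction}

This paper concerns Markov processes on $\R^d\times\R^d$ with formal generator
\begin{equation}\label{eq:gen}
 Q\varphi(u,v)+\bigl(1+\ip vD\bigr)\int_0^\infty\bigl(\varphi(u,v-\psi D)-\varphi(u,v)\bigr)e^{-\psi}\,\dif\psi ,
\end{equation}
and their use for perfect simulation in high dimension. Here $Q$ generates an explicitly solvable flow driven by an approximate force, and $D$ is the error in that force.

The Restore process of \citet{WPRS} corrects local dynamics $Q$ which do not preserve a target $\pi$ by regenerating from a density $\mu$ at rate $Q^*\pi/\pi+C\mu/\pi$. The rate in \eqref{eq:gen} is this rate for $C=1$ and the ideal choice $\mu=\pi$. We cannot draw from this $\mu$, but we do not have to: the small jump in \eqref{eq:gen} carries the removed mass exactly onto the target. We call this \emph{local regeneration}.

A principal attraction of Restore is that it gives exact draws when its rate is bounded away from zero. Its authors hoped that it might in this way remove the error from approximate methods. The difficulty is that $\mu$ must already resemble $\pi$; see \citet{McKimm}. Other general perfect samplers \citep{PW,Fill,MG,AGT,LDL} rely on monotonicity, an atom or an explicit minorization. On finite spaces rapid mixing suffices, at the price of running the chain to exponentially small error \citep{GLMP}. For continuous targets there are sharp bounds in fixed dimension \citep{OW} and for Lipschitz tilts of a Gaussian, where the cost is exponential in the squared Lipschitz constant \citep{VN}.

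Approximate sampling has advanced much further. For well-conditioned log-concave targets, the cost of accuracy in a R\'enyi divergence of fixed order has fallen from $d^{1/2}$ \citep{AC} to $d^{1/3}$ \citep{CCRZ}. In total variation, proximal samplers reach $d^{1/4}$ \citep{CCLZa,YGC}, and $d^{\varepsilon}$ queries suffice for constant error \citep{OAI}. These guarantees allow the output law to be wrong by a large factor on rare sets, which a perfect sampler may never be. We are not aware of a published exact sampler for this class whose cost is sublinear in $d$.

\subsection{Summary of results}

A \emph{query} returns the value and gradient of the potential at one point. We count only queries, and assume exact real arithmetic.

\begin{contribution}[Perfect simulation: Theorem~\ref{thm:main}]
Let $V\in C^2(\R^d)$ satisfy $I\preceq\nabla^2V\preceq\kappa I$ and $|\nabla V(0)|\le1$. A sample whose law is exactly proportional to $e^{-V}$ can be drawn with at most $C(\kappa\log 3d)^Cd^{1/4}$ expected queries, for an absolute constant $C$.
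\end{contribution}

For comparison, $d^{1/4}$ is the classical cost of one trajectory of Hamiltonian Monte Carlo, started in stationarity on a smooth product target \citep{BPRSS}. The proof has three parts.

\begin{contribution}[Invariance: Theorem~\ref{thm:inv}]
The process \eqref{eq:gen} can be simulated without a global bound on its rate. It yields a sub-invariant kernel $K$ which costs $\tO(d^{1/4})$ queries, as does its time reversal.
\end{contribution}

\begin{contribution}[Coupling: Proposition~\ref{prop:couple}]
The kernel $K$ forgets its starting point, with a sub-Gaussian error estimate valid at every level of probability.
\end{contribution}

\begin{contribution}[Reduction: Theorem~\ref{thm:red}]
One exact draw from the target can be produced from $O(\log d)$ runs of $K$ and $O(\log d)$ exact draws from targets much closer to a Gaussian.
\end{contribution}

Several ideas are borrowed. The Gaussian augmentation is that of the proximal sampler \citep{LST}. The use of half a period of a corrected harmonic flow to reflect a conditional sample, and the resulting scale $d^{-1/4}$, come from \citet{CCLZa}; see also \citet{BGKR}. Gaussian smoothing combined with high-order quadrature appears in \citet{CCLZb}, and exact samplers with small velocity jumps in \citet{MRZ}. Coupling Hamiltonian trajectories through common momenta follows \citet{MS} and \citet{HJ}. Bernoulli factories entered perfect simulation with \citet{AGT}, and the recursive view of perfect samplers is that of \citet{Huber}.

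\section{The locally regenerating process}\label{sec:process}

We write $\gamma$ for the standard Gaussian law and its density, and $\varpi$ for the number $3.14\ldots$.

\begin{assumption}[Target]\label{ass}
We have $\pi(\dif x)\propto e^{-F(x)}\gamma(\dif x)$, where $F\in C^2(\R^d)$, $|\nabla F(0)|\le1$ and $\|\nabla^2F\|\le\delta\le1-1/\kappa$, with $\kappa\ge2$.
\end{assumption}

Throughout, $C$ denotes an absolute constant. For large absolute constants $C_1,C_2,C_3$, chosen in this order, put
\[
 M=(C_1\log d)^4,\quad L=\lceil C_2\kappa M\rceil,\quad \sigma=L^{-C_3},\quad N=L^2,\quad R=L\sqrt d .
\]
We assume that $d\ge\sigma^{-3}$; this will be arranged by adding coordinates. The notation $A\lesssim B$, or $A=\tO(B)$, means $|A|\le CL^CB$ with $C$ independent of $C_3$. In particular, a quantity which is $\tO(\sqrt\sigma)$ is smaller than any prescribed power of $1/L$.

Let $s=1/4$ and $c=\sqrt{1-s^2}$. Given an integer $q$, let $\beta=\varpi/(4q)$ and define $h$ by $\tan\beta=sh/\sqrt{1-h^2}$. We take the least $q$ for which $h\le\sigma$ and $\delta h^2\sqrt d\le\sigma$. Then
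\begin{equation}\label{eq:q}
 q\asymp 1/h\le C\sigma^{-1}\bigl(1+\sqrt\delta\,d^{1/4}\bigr).
\end{equation}
Finally, set $\rho=\sqrt{1-c^2h^2}$, $\eta=\min(h^2,\sigma/\sqrt d)$ and $t_*=\sigma/h^2$. Note that $\rho\sin\beta=sh$, $\rho\cos\beta=\sqrt{1-h^2}$, $\eta\ge\max(\delta h^2,1/d)$ and $2L\le t_*\le d$.

\subsection{The half-turn}

Let $f\in C^2(\R^d)$ and a smooth $g:[0,\varpi]\to\R^d$ be given. The local dynamics are $\dot u=v$, $\dot v=-u-g(\theta)$. Put
\[
 H=f(u)+\tfrac12|u|^2+\tfrac12|v|^2,\qquad D=\nabla f(u)-g(\theta),\qquad \lambda=\ip vD ,
\]
so that $\dot H=\lambda$ along the local dynamics. At rate $1+\lambda$ we replace $v$ by $v-\psi D$, with $\psi\sim\mathrm{Exp}(1)$. The reason for this choice is the identity
\begin{equation}\label{eq:key}
 e^{-\psi}\bigl(1+\ip{v+\psi D}{D}\bigr)\frac{\gamma(v+\psi D)}{\gamma(v)}
 =-\frac{\dif}{\dif\psi}\Bigl[e^{-\psi}\frac{\gamma(v+\psi D)}{\gamma(v)}\Bigr].
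\end{equation}
Its integral over $\psi>0$ is one, so the mass which leaves with density $(1+\lambda)e^{-H}$ returns with density $e^{-H}$.

The rate need not be positive everywhere. However, its integral is available from one value of $f$. This permits the following simulation, in which the process \emph{dies} if a check fails.

\begin{algo}[Half-turn]\label{alg:half}
Take independent $\mathrm{Exp}(1)$ variables $E_i,\psi_i$ and set $\theta_0=0$. For $i=1,\dots,N$:
\begin{enumerate}
\item Along the local dynamics started at time $\theta_{i-1}$, define $A(\theta)=\theta-\theta_{i-1}+H(\theta)-H(\theta_{i-1})$. Die if $A(\varpi)<0$. If $0\le A(\varpi)\le E_i$, return $(u_\varpi,v_\varpi)$.
\item Otherwise bisect $[\theta_{i-1},\varpi]$ exactly $\lceil 10\log_2d\rceil+2$ times, always keeping the half $[\theta_-,\theta_+]$ with $A(\theta_-)\le E_i<A(\theta_+)$.
\item Die unless the computed values of $A$, including those at $\theta_{i-1}$ and $\varpi$, increase with $\theta$, and $|\lambda(\theta_-)|\le1/2$, and $\psi_i\le N$.
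\item Draw $\theta_i$ by rejection from the density proportional to $(1+\lambda)e^{-A}$ on $[\theta_-,\theta_+]$. At time $\theta_i$ replace $v$ by $v-\psi_iD_i$, where $D_i$ is the current value of $D$.
\end{enumerate}
Die if the loop is exhausted.
\end{algo}

\subsection{Steps and trajectories}

A \emph{state} is a pair $X=(x,a)$. Let $\hp$ be its law when $x\sim\pi$ and $a=\rho x+ch\xi$, with $\xi\sim\gamma$ independent. Adding a momentum $b$, let $\Pi=\hp\otimes\gamma$.

Let $\tau_1,\dots,\tau_L$ be the Gauss--Legendre nodes in $[-1,1]$, with Lagrange polynomials $\ell_j$ and weights $m_j=\int\ell_j=\int\ell_j^2>0$. We have $\sum m_j=2$, and the inequalities of Nikolskii and Markov give $|\ell_j|,|\ell_j'|\lesssim1$.

\begin{algo}[One step from $(x,a,b)$]\label{alg:step}\leavevmode
\begin{enumerate}
\item Let $Y=a\cos\beta+b\sin\beta$ and $P=b\cos\beta-a\sin\beta$. Die unless $|Y|,|P|\le R$. Put $\bar Y=\sqrt{1-h^2}\,Y$, $G=\nabla F(\bar Y)$, $p=P-shG$ and
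\[
 f(u)=F(\bar Y-h^2G+hu)-h\ip Gu .
\]
Define $z$ by $x=\bar Y-h^2G+h(cz-sp)$.
\item Update $z$ by $N$ independence Metropolis steps with proposal $\gamma$ and target proportional to $e^{-f(cz-sp)}\gamma(z)$. Die if none is accepted. Put $u=cz-sp$ and $w=sz+cp$.
\item Draw $v,\zeta\sim\gamma$. Die unless $|z|,|v|,|\zeta|\le R$. Put
\[
 \zeta_j=-\frac{s\tau_j}{c}\,w+\Bigl(1-\frac{s^2\tau_j^2}{c^2}\Bigr)^{1/2}\zeta,\qquad
 g(\theta)=\sum_j\ell_j(\cos\theta)\nabla f(\zeta_j),
\]
and run Algorithm~\ref{alg:half} from $(u,v)$.
\item Let $P^+=cw+su_\varpi-shG$, and return
\[
 x^+=\bar Y-h^2G+hu_\varpi,\quad a^+=Y\cos\beta+P^+\sin\beta,\quad b^+=P^+\cos\beta-Y\sin\beta .
\]
\end{enumerate}
\end{algo}

The force $g$ has two essential features. It does not depend on $(u,v)$, which gives invariance. Yet through $w$ it predicts, to high order, the part of the true force which is determined by $(Y,p)$. This gives the coupling.

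A \emph{trajectory} draws $b\sim\gamma$, takes $q$ steps and discards the momentum. The sub-Markov kernel $K$ runs $L^2$ trajectories, at an expected cost of $\tO(q)$ queries. We collect in $\omega$ all of its random inputs, apart from those which place the $\theta_i$ within their intervals, and write $K=\E K_\omega$.

We record some deterministic bounds. We have $\|\nabla^2f\|\le\eta$ and $|\nabla f(u)|\le\eta(|u|+h|G|)$. Write $u_\theta=u^0_\theta+e_\theta$, where $u_\theta^0=u\cos\theta+v\sin\theta$ and
\begin{equation}\label{eq:e}
 e_\theta=-\int_0^\theta\sin(\theta-\theta')g(\theta')\,\dif\theta'-\sum_{\theta_i\le\theta}\psi_i\sin(\theta-\theta_i)D_i .
\end{equation}
Once the norm checks are passed, any path with at most $N$ jumps, each with $\psi_i\le N$, has $|D|\lesssim\sigma+\eta|e|$. Hence
\begin{equation}\label{eq:det}
 |g|,\ |\dot g|,\ |D|,\ |\dot D|,\ |e|,\ |\dot e|\lesssim\sigma ,\qquad\text{and } |\dot\lambda|\le d\text{ between jumps.}
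\end{equation}
Thus $1+\lambda\in[1/4,2]$ on $[\theta_-,\theta_+]$, and the rejection step has bounded expected cost. Every surviving output of $K$ has $|a|\le d$. Also
\begin{equation}\label{eq:P}
 P^+=P-2shG+se_\varpi .
\end{equation}

\section{Invariance}\label{sec:inv}

\begin{theorem}\label{thm:inv}
A step maps $\Pi$ to a measure dominated by $\Pi$. There is a sub-Markov kernel $K^*$, which can be simulated from any state with $\tO(q)$ queries, such that
\[
 \hp(\dif X)\,\mathbb P(\dif\omega)\,K_\omega(X,\dif Z)=\hp(\dif Z)\,K^*\bigl(Z,\dif(X,\omega)\bigr).
\]
In particular $\hp K\le\hp$.
\end{theorem}

\begin{proof}
We reverse each operation. Put $z^\flat=(x-\rho a)/(ch)$. Under $\Pi$, the triple $(Y,P,z^\flat)$ is standard Gaussian tilted by $e^{-F(x)}$, where $x=\bar Y+h(cz^\flat-sP)$. Since $z=z^\flat+chG$, completing the square shows that, given $Y$, the pair $(p,z)$ has density proportional to
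\begin{equation}\label{eq:cond}
 e^{-f(cz-sp)}\gamma(p)\gamma(z).
\end{equation}
Equivalently, $(u,w)$ has density proportional to $e^{-f(u)}\gamma(u)\gamma(w)$. The same computation with $(\beta,s)$ replaced by $(-\beta,-s)$ shows that line 4 is a bijection which takes this law of $(Y,u,w)$ back to $\Pi$.

A Metropolis update with proposal $z'$, uniform variable $U$ and acceptance ratio $r$ is the measure-preserving involution which sends $(z,z',U)$ to $(z',z,U/r)$ if $U\le r$, and is otherwise the identity. It is reversed, with its inputs, by drawing fresh $(z',U)$ and applying it again. Discarded Gaussian variables are reversed by drawing them afresh.

It remains to reverse the half-turn for fixed $(Y,w,\zeta)$, and hence fixed $f$ and $g$. When the monotonicity check is passed, the bisection ends in $[\theta_-,\theta_+]$ exactly when $E_i\in[A(\theta_-),A(\theta_+))$. All checks are therefore functions of the path alone. With initial density $e^{-H}$, the variables $(u_0,v_0)$ and $(\theta_i,\psi_i)_i$ of a path which passes them have density
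\[
 e^{-H(0)}\exp\Bigl(-\varpi-\int_0^\varpi\lambda\,\dif\theta\Bigr)\prod_i\bigl(1+\ip{v_i^-}{D_i}\bigr)e^{-\psi_i},
\]
where $v_i^-$ and $v_i^+$ are the velocities before and after the $i$th jump. Since $\dot H=\lambda$ between jumps, this equals
\begin{equation}\label{eq:rev}
 e^{-H(\varpi)}\,e^{-\varpi}\prod_i e^{-\psi_i}\bigl(1+\ip{v_i^++\psi_iD_i}{D_i}\bigr)\frac{\gamma(v_i^++\psi_iD_i)}{\gamma(v_i^+)} .
\end{equation}
For fixed $(\theta_i,\psi_i)_i$, the map $(u_0,v_0)\mapsto(u_\varpi,v_\varpi)$ is composed of rotations, translations and shears, so it preserves volume. By \eqref{eq:det}, a surviving path has $1+\ip{v_i^+}{D_i}>0$. By \eqref{eq:key}, each factor of the product in \eqref{eq:rev} is then a probability density in $\psi_i$.

So \eqref{eq:rev} describes the following backward simulation. Take the $\theta_i$ from a unit Poisson process, and die if there are $N$ or more. Follow the local dynamics backwards. At $\theta_i$, die unless $1+\ip{v_i^+}{D_i}>0$; otherwise draw $\psi_i$ from \eqref{eq:key} and undo the jump. Then apply all the forward checks to the reconstructed step. Finally, draw each $E_i$ conditionally on the interval prescribed by the path, and draw the unused variables afresh.
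\end{proof}

\section{Limiting properties}\label{sec:limit}

\subsection{Coupling}

For two states we write $\mathrm{dist}(X,X')=|a-a'|$.

\begin{proposition}\label{prop:couple}
Under Assumption~\ref{ass} the following hold.
\begin{enumerate}
\item[(a)] Let $t\ge2L$, and let $\mu\le e^t\hp$ be a probability measure. Then $Z\sim\mu K$ can be coupled with a state $Z'$, whose law on survival is at most $2\hp$, so that the following has probability at least $1-e^{-t}$: either $Z$ dies, or both survive and $\mathrm{dist}(Z,Z')\le\sqrt t/L^2$.
\item[(b)] Let $\mu\le e^{t_*}\hp$ be a sub-probability measure under which $x$ given $a$ has the same law as under $\hp$. Then $K$ kills at most $e^{-2L}$ of the mass of $\mu$.
\item[(c)] Run $K_\omega$ from two independent draws of $\hp$, with the same $\omega$. With probability at least $1-e^{-L}$, both runs survive and end within distance $1/L$.
\item[(d)] With $\tO(q)$ queries one can draw $a_\circ$, with $|a_\circ|\le d$, which can be coupled with $(x,a)\sim\hp$ so that $|a_\circ-a|\le\sqrt{t_*}/L^2$ with probability at least $0.9$.
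\end{enumerate}
\end{proposition}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

\subsection{A warm start}

Given a state $X$, let $y\sim N(a/\rho,\varsigma I)$, where $\varsigma=1/M-c^2h^2/\rho^2\in[1/(2M),1/M]$. Denote the density of $y$ by $n_y(X)$. Under $\hp$ we have $y\sim N(x,I/M)$ given $x$. So a draw from $\hp(\cdot\mid y)$ consists of a draw of $x$ from
\[
 \pi_y(\dif x)\propto e^{-M|x-y|^2/2}\pi(\dif x),
\]
followed by a Gaussian draw of $a$. We refer to an exact draw from $\pi_y$ as a \emph{call}, and assume for now that calls are available. Let $S$ be the $\hp$-reversible kernel which draws $y$ and then a state from $\hp(\cdot\mid y)$.

By Jensen's inequality, the log-density of $y$ under $\hp$ is at least $-2|y|^2-d^2$. Comparing it with $\log n_y(X)$ gives
\begin{equation}\label{eq:dom}
 S(X,\cdot)\le e^{d^5}\hp\qquad\text{whenever }|a|\le2d^2 .
\end{equation}
Norms of functions on states are taken in $L^p(\hp)$.

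\begin{lemma}\label{lem:warm}
There is a law $\nu$ with $\|\dif\nu/\dif\hp\|_2\le B$ which can be sampled with $O(\log d)$ calls and $\tO(q)$ queries in expectation. Here $B\ge1$ is an absolute constant, independent of $C_1,C_2,C_3$.
\end{lemma}

\begin{proof}
We first show that $KS$ is hypercontractive. Let $A_1,A_2$ be sets of positive measure. Apply Proposition~\ref{prop:couple}(a) with $\mu=\hp(\cdot\mid A_1)$ and $t=2L-\log(\hp(A_1)\hp(A_2))$. When $\mathrm{dist}(Z,Z')\le\sqrt t/L^2$, H\"older's inequality for a Gaussian shift gives
\[
 S(Z,A_2)\le S(Z',A_2)^{0.9}\exp\bigl(4.5\,\mathrm{dist}(Z,Z')^2/(\rho^2\varsigma)\bigr)\le S(Z',A_2)^{0.9}e^{t/L^2}.
\]
Taking expectations,
\[
 \int_{A_1}KS1_{A_2}\,\dif\hp\le\hp(A_1)\bigl[e^{-t}+2\hp(A_2)^{0.9}e^{t/L^2}\bigr]\le C\bigl(\hp(A_1)\hp(A_2)\bigr)^{0.85}.
\]
Since $0.85\cdot\frac43>1$, Markov's inequality gives $\int_0^\infty\hp(\varphi>r)^{0.85}\dif r\le C\|\varphi\|_{4/3}$. Integrating over level sets, we see that $KS$, acting on densities, has norm at most an absolute constant $C_0\ge1$ from $L^{4/3}$ to $L^4$. It is also a contraction on $L^1$. By the Riesz--Thorin theorem, for $0<\alpha\le1/4$ it has norm at most $C_0^{4\alpha}$ from $L^{1/(1-\alpha)}$ to $L^{1/(1-3\alpha)}$.

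Start from $a_\circ$, apply $S$, and then apply $KS$ a further $m=\lceil\log_3d^5\rceil+1$ times. By \eqref{eq:dom}, the density after the first $S$ has norm at most $e$ in $L^{1/(1-\alpha)}$ for $\alpha=3^{1-m}/4$. Each application of $KS$ triples $\alpha$, so the final density has $L^4$ norm at most $eC_0^{3/2}$.

We check that at least half of the mass survives. In the coupling of Proposition~\ref{prop:couple}(d), the first $y$ has likelihood ratio at most $e^{t_*}$, relative to $N(a/\rho,\varsigma I)$, with probability at least $0.8$. So the law after the first $S$ has a part of mass $0.8$ which satisfies the hypotheses of (b). These hypotheses are preserved by $KS$, so this part loses at most $me^{-2L}$. We obtain $\nu$ by repeating until survival, and take $B=2eC_0^{3/2}$.
\end{proof}

\subsection{Uniform escape from small sets}

Proposition~\ref{prop:couple} says little about survival from exceptional states, whereas exactness concerns every state. The next lemma converts a bound in mean into a uniform one. A \emph{$p$-coin} is a routine which returns independent Bernoulli($p$) variables.

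\begin{lemma}\label{lem:escape}
Fix $\epsilon\in(0,1)$, and let $C_2$ be large in terms of $\epsilon$. Suppose that a $\phi(X)$-coin is available at every state, and that $\hp(\phi)\le e^{-L/4}$. Then there is a product $U$ of $\hp$-reversible Markov kernels with
\[
 U\phi(X)\le\epsilon\qquad\text{for every }X .
\]
From any initial density of $L^2$ norm at most $B$, both $U$ and its time reversal use $O_\epsilon(1)$ expected calls, queries and flips.
\end{lemma}

\begin{proof}
Let $k=\lceil5/\epsilon\rceil$, $\bar S=k^{-1}\sum_{j=0}^{k-1}S^j$ and $\phi'=1-(1-\bar S\phi)^k$. A $\phi'$-coin is available, and $\hp(\phi')\le ke^{-L/4}$. Let $W$ be the kernel which proposes from $S$ and accepts if the $\phi'$-coin at the proposal shows heads. It is reversible for $\phi'\hp$.

Let $U_0$ flip the $\phi'$-coin at the current state. On tails it stays there. On heads it applies $W$ a number of times uniform on $\{0,\dots,n-1\}$, where $n=d^6$. Then $U_0$ is $\hp$-reversible.

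Let $I$ make an independence Metropolis move with proposal $x'\sim N(0,2\kappa I)$, $a'\sim\hp(\cdot\mid x')$, and then redraw $a$ given $x$. Up to a constant, the log-weight of this move lies between $-|x|^2-|x|$ and $|x|-|x|^2/(4\kappa)$. Thus a proposal with $|x'|\le d$ is always accepted from $|x|\ge d^2$. From any state, $I$ therefore reaches $|a|\le2d^2$ with probability at least $1-1/k$.

We take $U=ISU_0\bar S$. The long loop is entered with probability at most $B\hp(\phi')^{1/2}\le1/n$, which gives the cost bound.

Next we bound the norm $\varrho$ of $\sqrt{\phi'}S\sqrt{\phi'}$ on $L^2$. For $\varphi\ge0$ with $\|\varphi\|_2=1$, let $\chi(y)=\hp(\sqrt{\phi'}\varphi\mid y)$. Then $\varrho=\sup_\varphi\E\chi^2$, and $(\E\chi)^2\le\hp(\phi')$. The law of $a$ is log-concave, so $a/\rho$ has covariance at most $\varsigma I$ given $y$, by the Brascamp--Lieb inequality. Writing $\nabla\chi$ as a conditional covariance, we get $\E|\nabla\chi|^2\le1/\varsigma\le2M$. The law of $y$ has log-Sobolev constant at most $\kappa+1/M\le 2\kappa$. By Jensen's inequality,
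\[
 \E\chi^2\,\log\bigl(\E\chi^2/\hp(\phi')\bigr)\le\mathrm{Ent}(\chi^2)\le8\kappa M .
\]
Since $L\ge C_2\kappa M$, it follows that $\varrho\le4^{-k}$.

The accepting part of $W$ has norm $\varrho$ on $L^2(\phi'\hp)$. Start $SU_0$ from $|a|\le2d^2$, and continue the loop for $n$ steps. By \eqref{eq:dom}, the probability of entering the loop and accepting at least $n/k$ times is at most $e^{d^5}2^n\varrho^{n/k}\le1/k$. The acceptance probability of $W$ is $S\phi'$. So, on the event of heads, the integral of $S\phi'$ at the output of $U_0$ is at most $2/k$. Since
\[
 \bar S\phi\le S\bar S\phi+1/k\le S\phi'+1/k,
\]
heads contributes at most $3/k$ to $U\phi$. Tails contributes at most $\sup_{0\le r\le 1}r(1-r)^k\le1/k$, and the failure of $I$ at most $1/k$.
\end{proof}

\section{Exact sampling}\label{sec:exact}

We use the following result of \citet{NP}. Let $\Phi$ be real analytic on a closed interval $J\subset(0,1)$, with values in $(0,1)$. Then a $\Phi(p)$-coin can be built from a $p$-coin, for $p\in J$, with an expected number of flips bounded uniformly on $J$. By first passing to a $(1+p)/3$-coin, we may allow $J\subset[0,1]$.

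\begin{theorem}[Reduction]\label{thm:red}
Under Assumption~\ref{ass}, an exact draw from $\pi$ can be generated with at most $C\log d$ calls and $\tO(q)$ queries in expectation. The constant $C$ is independent of $C_1,C_2,C_3$. The expected sum of $\log(2+|y|)$ over all calls is $O(\log^2d)$.
\end{theorem}

\begin{proof}
We first allow the algorithm to consult an \emph{oracle} for independent draws from $\hp$, and remove it at the end. Let $\epsilon\le1/(64B^2)$ be a small absolute constant.

\emph{Step 1: a kernel which forgets every starting point.} Run $K_\omega$ from $X$ and from a draw of $\nu$, with a common $\omega$. Let $\phi_1(X)$ be the probability that a run dies or that they end more than $1/L$ apart. By Proposition~\ref{prop:couple}(c) and Cauchy--Schwarz, $\hp(\phi_1)\le Be^{-L/2}$. Let $U_1$ be given by Lemma~\ref{lem:escape}, and put $T=U_1KS$.

From two states within distance $1/L$, the laws of $S$ differ by at most $\epsilon$ in total variation. Hence $|T\varphi-\nu KS\varphi|\le2\epsilon$ whenever $0\le\varphi\le1$, and so
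\begin{equation}\label{eq:osc}
 |T\varphi(X)-\nu T\varphi|\le4\epsilon\qquad\text{for every }X .
\end{equation}

\emph{Step 2: a proposal.} Draw $\omega$, then $Z'\sim\nu K_\omega$, then $y$ from $Z'$. Fail if $Z'$ dies. Given these variables, define
\[
 \varphi(X)=\int K_\omega(X,\dif Z)\min\Bigl(1,\frac{n_y(Z)}{n_y(Z')}\Bigr),\qquad
 \alpha=\hp T\varphi,\qquad\tilde\alpha=\nu T\varphi .
\]
An $\tilde\alpha$-coin needs no oracle, and a flip of an $\alpha$-coin consults it once. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
 \tilde\alpha^2\le B^2\alpha .
\end{equation}
With probability $\tilde\alpha^4(\tilde\alpha+8\epsilon)/2$, output a draw from $\hp(\cdot\mid y)$; otherwise fail. This probability equals $\alpha\,\mathsf b$, where
\[
 \mathsf b=\tfrac12\tilde\alpha^4+32\epsilon B^2\,\tilde\alpha^2\alpha_1\alpha_2,\qquad
 \alpha_1=\frac{\tilde\alpha^2}{4B^2\alpha},\qquad
 \alpha_2=\frac12+\frac{\tilde\alpha-\alpha}{16\epsilon},
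\]
with $\mathsf b=0$ if $\tilde\alpha=0$.

\emph{Step 3: a $\mathsf b$-coin which seldom consults the oracle.} Repeatedly flip either an $\tilde\alpha^2/B^2$-coin or an $\alpha$-coin, chosen at random, until one shows heads. This takes at most $2/\alpha$ flips on average. The first coin wins with probability $r=\tilde\alpha^2/(\tilde\alpha^2+B^2\alpha)$, and $r\le1/2$ by \eqref{eq:cs}. Since $\alpha_1=r\cdot\frac1{4(1-r)}$, we obtain an $\alpha_1$-coin from $O(1/\alpha)$ flips. We flip it only after an $\tilde\alpha^2$-coin has shown heads. By \eqref{eq:cs}, this gives an $\tilde\alpha^2\alpha_1$-coin with $O(B^2)$ expected flips.

For $\alpha_2$, take one draw $X$ from the oracle. By \eqref{eq:osc}, the number $\frac12+(\tilde\alpha-T\varphi(X))/(16\epsilon)$ lies in $[1/4,3/4]$. It is an affine function of $(1+\tilde\alpha-T\varphi(X))/2$. We therefore get a coin for it from $O_\epsilon(1)$ flips, none of which needs the oracle. Its average over $X$ is $\alpha_2$. Altogether, a flip of the $\mathsf b$-coin consults the oracle at most $C\epsilon B^4$ times on average.

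\emph{Step 4: the density of the proposal.} Expand the factor $\alpha$ in the acceptance probability $\alpha\,\mathsf b$. The output of Step 2 then has law
\begin{equation}\label{eq:law}
 \int\mathbb P(\dif\omega)\,\hp TK_\omega(\dif Z)\,\nu K_\omega(\dif Z')\,
 \min\bigl(n_y(Z),n_y(Z')\bigr)\,\mathsf b\;\hp(\cdot\mid y)\,\dif y .
\end{equation}
Consider the following experiment, started from a state $X^\circ$.
\begin{enumerate}
\item[(i)] Draw $y$ from $X^\circ$, then $Z\sim\hp(\cdot\mid y)$, then $(X,\omega)\sim K^*(Z,\cdot)$.
\item[(ii)] From $X$, apply $S$ and then an independent $K^*$.
\item[(iii)] Draw $Z'\sim\nu K_\omega$.
\item[(iv)] Flip a $\min(1,n_y(Z')/n_y(Z))$-coin and a $\mathsf b$-coin.
\end{enumerate}
Let $\mathsf a(X^\circ)$ be the probability that nothing dies and both coins show heads. Suppose that $X^\circ\sim\hp$. Since $\hp T=\hp KS$, Theorem~\ref{thm:inv} shows that, on survival of (i) and (ii), the variables have joint law
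\begin{equation}\label{eq:fwd}
 \hp T(\dif X)\,\mathbb P(\dif\omega)\,K_\omega(X,\dif Z)\,n_y(Z)\,\dif y\;\hp(\dif X^\circ\mid y).
\end{equation}
Hence \eqref{eq:law} is exactly $\mathsf a\hp$, and the experiment is an $\mathsf a$-coin.

\emph{Step 5: making the density constant.} Replace (iv) by four independent draws $Z_1,\dots,Z_4\sim\nu TK_\omega$. Let $1-\phi_2(X^\circ)$ be the probability that nothing dies and that the values of $n_y$ at $Z,Z',Z_1,\dots,Z_4$ lie within a factor $2$ of each other. Since $\mathsf b\ge\tilde\alpha^4/2$, we have $\mathsf a\ge2^{-6}(1-\phi_2)$.

To bound $\hp(\phi_2)$, use \eqref{eq:fwd}. The six runs start from independent states whose densities have $L^2$ norm at most $B$. By Proposition~\ref{prop:couple}(c) and Cauchy--Schwarz, nothing dies and the six outputs are within distance $2/L$ of each other, except with probability $CB^2e^{-L/2}$. The noise in $y$ is independent of these outputs. The log-ratios of the values of $n_y$ are then Gaussian, with mean and variance $O(M/L^2)$. Thus $\hp(\phi_2)\le e^{-L/4}$.

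Let $U_2$ be given by Lemma~\ref{lem:escape} for $\phi_2$, so that $U_2\mathsf a\ge2^{-7}$ everywhere. Move the proposal by the time reversal of $U_2$. Its density becomes $U_2\mathsf a$, for which we have a coin. Accept with probability $2^{-8}/U_2\mathsf a$. This takes a bounded expected number of flips, independently of $\epsilon$. The accepted state has law exactly $2^{-8}\hp$, and we repeat until acceptance.

\emph{Step 6: removing the oracle.} Fix $\epsilon$ so small that the expected number of consultations is at most $1/2$. Answer each one by an independent run of the algorithm itself. Compare this with the version which uses the true oracle at depth $j$. That version is exact, by induction, and it reaches depth $j$ with probability at most $2^{-j}$. So the recursion terminates almost surely and is exact. By Wald's identity it at most doubles every expected cost.

All kernels above are sub-invariant for $\hp$. Hence $U_1$, $U_2$ and their reversals are always started from densities of $L^2$ norm at most $B$. The factories need a bounded expected number of flips, whatever their arguments. In expectation we therefore use $O(1)$ draws from $\nu$, runs of $K$ or $K^*$, and further calls.

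Finally, each $y$ is drawn either from a state with $|a|\le d$, or from a density of $L^2$ norm at most $B$. Even if every loop of length $d^6$ is counted in full, the expected sum of $|y|$ over the calls is at most $d^C$. The last assertion follows by concavity of the logarithm.
\end{proof}

\begin{theorem}[Perfect simulation]\label{thm:main}
There is an algorithm which, given $\kappa$ and query access to $V\in C^2(\R^d)$ with $I\preceq\nabla^2V\preceq\kappa I$ and $|\nabla V(0)|\le1$, terminates almost surely and returns a point whose law is exactly proportional to $e^{-V}$. Its expected number of queries is at most $C(\kappa\log3d)^Cd^{1/4}$.
\end{theorem}

\begin{proof}
We may assume that $\kappa\ge2$. Then $F(x)=V(x/\sqrt\kappa)-|x|^2/2$ satisfies Assumption~\ref{ass} with $\delta=1-1/\kappa$. Adding independent Gaussian coordinates, up to a dimension of at most $\max(d,C\kappa^C)$, ensures that $d\ge\sigma^{-3}$.

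Each call is a problem of the same type, with $\delta$ replaced by $\delta/M$. Indeed, substitute $x=x_0+x'/\sqrt{1+M}$ in $\pi_y$. The new perturbation of $\gamma$ has Hessian bounded by $\delta/M$. Its gradient at zero is $(\nabla F(x_0)+(1+M)x_0-My)/\sqrt{1+M}$. This has norm at most one after $O(\log d+\log(2+|y|))$ iterations of the contraction $x_0\mapsto(My-\nabla F(x_0))/(1+M)$.

We apply Theorem~\ref{thm:red} recursively, until the first level $k_0$ at which $\delta\le1/d$. There we use rejection sampling from the Gaussian envelope given by $F(x)\ge F(0)+\ip{\nabla F(0)}x-\delta|x|^2/2$. A proposal $x$ is accepted with probability at least $e^{-\delta|x|^2}$, so the expected cost is bounded.

Choose $C_1$ so that the expected number of calls in Theorem~\ref{thm:red} is at most $M^{1/4}/2$. We have $M^{k_0}\le Md$. By \eqref{eq:q}, the total expected number of queries is
\[
 \lesssim\sigma^{-1}\sum_{k=0}^{k_0}2^{-k}M^{k/4}\bigl(1+M^{-k/2}d^{1/4}\bigr)\lesssim\sigma^{-1}d^{1/4}.\qedhere
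\]
\end{proof}

\section{Conclusions}

For well-conditioned log-concave targets, exact independent draws can be had at a cost which grows like $d^{1/4}$. In particular, any $\pi$-invariant process can be given true regenerations from $\mu=\pi$ at that cost each. The Restore formula is decisive because its rate is linear in the error of the local dynamics. Its integral is then an energy difference, which one query reveals exactly.

We have not proved a matching lower bound. Nor have we optimized the powers of $\kappa$ and $\log d$, and the constants are much too large for the complete algorithm to be practical. The optimal dependence on $\kappa$ is a natural next question. The process \eqref{eq:gen} is simple, and may be worth testing as a Markov chain sampler in its own right.

\appendix
\section{Proofs}\label{app}

We prove Proposition~\ref{prop:couple}. For a locally Lipschitz function $\varphi$ of a standard Gaussian vector, the Maurey--Pisier inequality \citep{Pisier} gives, for $k\ge1$,
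\begin{equation}\label{eq:MP}
 \|\varphi-\E\varphi\|_k\le C\sqrt k\,\|\nabla\varphi\|_k,\qquad
 \E e^{\varphi-\E\varphi}\le\E e^{2|\nabla\varphi|^2}.
\end{equation}
When $|Y|\le R$, we have $|\nabla f(u)|\le\eta|u|+\tO(\sigma)$. By \eqref{eq:MP}, the law \eqref{eq:cond} then has a density of $L^2$ norm at most $2$ with respect to the standard Gaussian. If also $|P|\le R$, the same holds for the law of $z$ given $(Y,p)$.

For fixed $(Y,p)$, a bar over a function of $\Xi=(z,v,\zeta)$ denotes its mean when $\Xi$ is standard Gaussian. Let $\Theta$ be a grid of mesh $d^{-10}$ in $[0,\varpi]$. Put
\begin{gather*}
 D^0_\theta=\nabla f(u^0_\theta)-g(\theta),\qquad \lambda^0_\theta=\ip{\dot u_\theta^0}{D_\theta^0},\\
 J_j=\ip u{\nabla f(\zeta_j)}-h^{-1/2}\bigl[f(\zeta_j\cos\sqrt h+u\sin\sqrt h)-f(\zeta_j)\bigr].
\end{gather*}

\subsection{Good configurations}

\begin{lemma}\label{lem:good}
Let $2L\le t\le t_*$. With $\Pi$-probability at least $1-e^{-3t}$ we have $|Y|,|P|\le R$ and
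\begin{gather*}
 \max_{\Theta}|\bar D^0_\theta|\lesssim\eta\sqrt t,\qquad
 \max_\Theta|\bar\lambda^0_\theta|+\int_0^\varpi|\bar\lambda^0_\theta|\,\dif\theta\lesssim\eta t,\\
 \max_j\Bigl(\overline{|J_j|^{8L}}\Bigr)^{1/(8L)}\lesssim\sigma\sqrt{ht}.
\end{gather*}
\end{lemma}

We call such a configuration \emph{good}.

\begin{proof}
The norm bounds follow from concentration for the strongly log-concave law $\pi$, since $t\le d$. For the rest, fix $|Y|\le R$ and let $(p,\Xi)$ be standard Gaussian. It suffices to prove the corresponding bounds in $L^k$, with $k=8t$, for each fixed $\theta$ and $j$. Markov's inequality, a union bound and the $L^2$ bound on the density \eqref{eq:cond} then finish the proof.

Let $\mathcal O_\tau\varphi(p)=\E\varphi(\tau p+\sqrt{1-\tau^2}\,\xi)$ be the Mehler operator. Both $u^0_\theta$ and $\zeta_j$ are standard Gaussian, and their correlations with $p$ are $-s\cos\theta$ and $-s\tau_j$. Hence $\bar D^0_\theta=\mathcal O_{1/2}\Psi$, where
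\[
 \Psi=\Bigl[\mathcal O_{-2s\cos\theta}-\sum_j\ell_j(\cos\theta)\,\mathcal O_{-2s\tau_j}\Bigr]\nabla f .
\]
The bracket multiplies the Hermite component of degree $i$ by
\[
 (-\tfrac12)^i\Bigl[\cos^i\theta-\sum_j\ell_j(\cos\theta)\tau_j^i\Bigr],
\]
which vanishes for $i<L$. So $\|\Psi\|_2\lesssim2^{-L}\sigma\le\eta$. The Lipschitz constant of $\Psi$ is $\tO(\eta)$. Applying \eqref{eq:MP} to $|\Psi|$ gives $\|\bar D^0_\theta\|_k\le\|\Psi\|_k\lesssim\eta\sqrt k$.

The vector $D^0_\theta$ is a function of $(u^0_\theta,w,\zeta)$, which is independent of $\dot u^0_\theta$. Also $p=cw-s(u^0_\theta\cos\theta-\dot u^0_\theta\sin\theta)$. For a test function $\chi$, Gaussian integration by parts in $\dot u_\theta^0$ gives
\[
 \E[\chi(p)\lambda^0_\theta]=s\sin\theta\;\E\ip{\nabla\chi(p)}{\bar D^0_\theta}.
\]
Now write $p=\frac12\xi+\frac{\sqrt3}2\xi'$, with $\xi,\xi'$ independent standard Gaussians. We may replace $\bar D^0_\theta$ by $\Psi(\xi)$ on the right, and integrate by parts in $\xi'$. This yields
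\[
 \bar\lambda^0_\theta=\tfrac{2}{\sqrt3}\,s\sin\theta\;\E\bigl[\ip{\xi'}{\Psi(\xi)}\,\big|\,p\bigr].
\]
Therefore $\|\bar\lambda^0_\theta\|_k\le C\sqrt k\,\|\Psi\|_k\lesssim\eta k$.

Finally, $u$ and $\zeta_j$ are independent. Taylor's formula and rotation invariance give
\[
 \|J_j\|_k\le\sqrt h\,\bigl\|\ip u{\nabla^2f(\zeta)u}-\operatorname{tr}\nabla^2f(\zeta)\bigr\|_k+\sqrt h\,\|\Gamma\|_k,
\]
where $\Gamma=\operatorname{tr}\nabla^2f(\zeta)-\ip\zeta{\nabla f(\zeta)}$. Given $\zeta$, the first variable is a centred Gaussian quadratic form, so its norm is at most $C\eta(\sqrt{dk}+k)$. For $|\mu|\le1/(2\eta)$, the map $\zeta\mapsto\zeta+\mu\nabla f(\zeta)$ is a diffeomorphism. Changing variables,
\[
 1=\E\Bigl[\det(I+\mu\nabla^2f)\,e^{-\mu\ip\zeta{\nabla f}-\mu^2|\nabla f|^2/2}\Bigr]
 \ge\E\, e^{\mu\Gamma-\mu^2\eta^2d-\mu^2|\nabla f|^2/2}.
\]
By Cauchy--Schwarz, $\log\E e^{\mu\Gamma/2}\lesssim\mu^2\sigma^2$ for $|\mu|\le1/(C\eta)$. Hence $\|\Gamma\|_k\lesssim\sigma\sqrt k+\eta k$. As $k\le8d$, we conclude that $\|J_j\|_k\lesssim\sigma\sqrt{hk}$.
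\end{proof}

\subsection{One step}

Define the mean force $\cG(Y,P)=\frac12\sum_jm_j\overline{\nabla F(\bar Y-h^2G+h\zeta_j)}$. By \eqref{eq:e} and \eqref{eq:P},
\begin{gather}
 P^+=P-2sh\,\cG(Y,P)+\cE,\label{eq:rec}\\
 \cE=-s\sum_jm_j\bigl(\nabla f(\zeta_j)-\overline{\nabla f(\zeta_j)}\bigr)-s\sum_i\psi_i\sin\theta_i\,D_i .\label{eq:E}
\end{gather}
On survival, $|\cE|\lesssim\sigma$. We write $\Delta$ for the difference between two copies, and $r=|\Delta Y|+|\Delta P|$. Since the weights $m_j$ are positive,
\begin{equation}\label{eq:lip}
 |\Delta\cG|\le\delta|\Delta Y|+Chr .
\end{equation}
Call a configuration \emph{settled} if, before the Metropolis updates, $f(cz-sp)$ is within $1/4$ of its Gaussian mean over $z$. In the next lemma, if the step is followed by a new momentum, we condition on that momentum and assume that its norm is at most $R$.

\begin{lemma}\label{lem:step}
Let $2L\le t\le t_*$, and start from a good configuration.
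\begin{enumerate}
\item[(i)] Fix a unit vector $\mathbf n$. With probability at least $1-e^{-3t}$, either the step dies or $|\ip{\mathbf n}\cE|\lesssim\eta\sqrt t$.
\item[(ii)] The probability of surviving to an unsettled configuration is at most $e^{-3L}$. From a settled start, so is the probability of dying.
\item[(iii)] Start two copies from good settled configurations, with common $\omega$. Except with probability $\tO(hr+e^{-3L})$, both survive and
\[
 |\Delta\cE|\lesssim hr+\sigma\sqrt h\,(r+\sqrt t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On survival, $z$ is one of $N$ standard Gaussian proposals. After a union bound we may therefore treat $\Xi$ as standard Gaussian. Bounds on $\Theta$ extend to all $\theta$, since the quantities concerned are $d$-Lipschitz in $\theta$ once the norm checks are passed.

(i) Both $\ip{\mathbf n}{\nabla f(\zeta_j)}$ and $\ip{\mathbf n}{D^0_\theta}$ are $\tO(\eta)$-Lipschitz in $\Xi$. Also $|\bar D^0_\theta|\lesssim\eta\sqrt t$, and $D_i=D^0_{\theta_i}+\tO(\eta\sigma)$. Apply Gaussian concentration to \eqref{eq:E}.

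(ii) By \eqref{eq:MP}, with probability at least $1-e^{-4L}$ the values of $f$ at all proposals are within $1/4$ of their mean. From a settled start, every update whose uniform variable is below $e^{-1/2}$ is then accepted. There is such an update with probability at least $1-e^{-4L}$.

The gradient of $\lambda^0_\theta$ in $\Xi$ is $\tO(\sigma+\eta|\Xi|)$, and $|\bar\lambda^0_\theta|\lesssim\eta t_*\le\sigma$. So $\sup|\lambda^0|\lesssim\sigma$ with probability at least $1-e^{-4L}$. By \eqref{eq:det}, $\lambda=\lambda^0+\tO(\sigma^2)$ on every arc examined by Algorithm~\ref{alg:half}. Thus $|\lambda|\le1/2$ on all these arcs. The step then survives provided that $|z|,|v|,|\zeta|\le R$, all $\psi_i\le N$, and $E_1+\dots+E_N>2\varpi$. This proves the bound on dying.

For the other bound, put $f_{a,G}(z)=F(\rho a-c^2h^2G+chz)-ch\ip Gz$. This is $f(cz-sp)$ up to a constant. So a configuration is settled when $\Upsilon(a,G,z)=f_{a,G}(z)-\gamma(f_{a,G})$ has modulus at most $1/4$. Let $a',G',z'$ be the values at the start of the next step. Let $a'_0,G'_0$ be those which would result from $e_\varpi=0$; they do not depend on $\Xi$. On survival,
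\begin{gather*}
 a'=a'_0+\tO(h\sigma),\qquad G'=G'_0+\tO(\delta h\sigma),\\
 z'=-z+ch(G'-G)+ce_\varpi=-z+\tO(\sigma).
\end{gather*}
In this region the gradients of $\Upsilon$ in $a$, $G$ and $z$ are $\tO(\delta h\sqrt d)$, $\tO(h\sqrt d)$ and $\tO(\sigma)$. Hence $\Upsilon(a',G',z')=\Upsilon(a_0',G_0',-z)+\tO(\sigma^2)$. The first term on the right is centred, with gradient $\tO(\sigma+\eta|z|)$, so \eqref{eq:MP} applies.

(iii) For any points $\xi,\xi'$, the functions $f,f'$ of the two copies satisfy
\begin{equation}\label{eq:df}
 |\nabla f(\xi)-\nabla f'(\xi')|\le Chr+\eta|\xi-\xi'| .
\end{equation}
Consequently, if $\xi$ is a linear combination of $p,z,v,\zeta$ with bounded coefficients, then $\Delta[f(\xi)]$ is $Chr$-Lipschitz in $\Xi$.

As in (ii), the two copies accept some common proposal. After that they separate only if a uniform variable falls between their acceptance thresholds for some pair of proposals. By the Lipschitz bound, this has probability $\tO(hr)$. We may thus assume that they use the same $\Xi$, and that $|\lambda|\le1/2$ in both.

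Let $\Lambda^0(\theta)=\int_0^\theta\lambda^0$. This equals $f(u^0_\theta)-f(u)$ plus a combination, with coefficients $\tO(1)$, of the variables $\ip v{\nabla f(\zeta_j)}$ and $\ip u{\nabla f(\zeta_j)}$. As $v$ is independent of $\zeta_j$, the first kind differ between the copies by $\tO(hr)$ in $L^{8L}$. Write the second kind as $J_j$ plus $h^{-1/2}$ times a difference of values of $f$. Then \eqref{eq:MP} and goodness give
\[
 \bigl\|\Delta[\Lambda^0(\theta)-\bar\Lambda^0(\theta)]\bigr\|_{8L}\lesssim\sqrt h\,r+\sigma\sqrt{ht}.
\]
In each copy $|\bar\Lambda^0|\lesssim\eta t\le\sqrt{ht}$. So, with probability at least $1-e^{-4L}$,
\begin{equation}\label{eq:clock}
 \|\Delta\Lambda^0\|_\infty\lesssim\sqrt h\,(r+\sqrt t).
\end{equation}

The rest is deterministic. Let $\Lambda(\theta)=\int_0^\theta\lambda$ along the actual path, and set $\theta_i=\varpi$ for the jumps which do not occur. Then
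\[
 \theta_i+\Lambda(\theta_i)=\min\bigl(E_1+\dots+E_i,\ \varpi+\Lambda(\varpi)\bigr)+O(Nd^{-10}).
\]
The left side has slope at least $1/2$ in $\theta_i$. So $\mathfrak t=\max_i|\Delta\theta_i|$ is at most $4\|\Delta\Lambda\|_\infty+h$. Put $\mathfrak e=\|\Delta e\|_\infty+\int_0^\varpi|\Delta\dot e|$. By \eqref{eq:det} and \eqref{eq:df},
\[
 |\Delta g|\lesssim hr,\qquad |\Delta D_i|\lesssim hr+\sigma\mathfrak t+\eta\mathfrak e .
\]
Then \eqref{eq:e} gives $\mathfrak e\lesssim hr+\sigma\mathfrak t$. On the other hand,
\[
 \Lambda(\theta)-\Lambda^0(\theta)=f(u^0_\theta+e_\theta)-f(u^0_\theta)-\int_0^\theta\ip{\dot e}g ,
\]
so that $\|\Delta(\Lambda-\Lambda^0)\|_\infty\lesssim\sigma(\mathfrak e+hr)$. Combining these bounds with \eqref{eq:clock} yields $\mathfrak t\lesssim\sqrt h\,(r+\sqrt t)$. Finally, \eqref{eq:E} gives $|\Delta\cE|\lesssim hr+\sigma\mathfrak t$.
\end{proof}

\subsection{One trajectory}

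\begin{lemma}\label{lem:traj}
Suppose that two trajectories have the same initial momentum and obey \eqref{eq:rec}, for some force satisfying \eqref{eq:lip}. Let $r_k$ and $\cE_k$ refer to step $k$. Put $\vartheta_k=(2k-1)\beta$, $\fM_k=\sum_{l\le k}e^{\mathrm i\vartheta_l}\Delta\cE_l$ and $\fM=\max_k|\fM_k|$. Then
\[
 \max_kr_k\le C(|\Delta a_{\rm start}|+\fM),\qquad |\Delta a_{\rm end}|\le(\delta+Ch)|\Delta a_{\rm start}|+C\fM .
\]
\end{lemma}

\begin{proof}
Each rotation multiplies $a+\mathrm ib$ by $e^{-\mathrm i\beta}$. Hence
\[
 \Delta(Y_k+\mathrm iP_k)=e^{-\mathrm i\vartheta_k}\Bigl[\Delta a_{\rm start}+\mathrm i\fM_{k-1}-2sh\,\mathrm i\sum_{l<k}e^{\mathrm i\vartheta_l}\Delta\cG_l\Bigr].
\]
The same formula gives $\Delta(a+\mathrm ib)$ at the end, with $k=q+1$ and angle $\varpi/2$. Since $sh\le\beta$, Gr\"onwall's inequality proves the first claim. Taking real parts,
\[
 |\Delta Y_k|\le\cos\vartheta_k\,|\Delta a_{\rm start}|+2\beta\sum_{l<k}\sin(\vartheta_k-\vartheta_l)|\Delta Y_l|+C(\fM+h|\Delta a_{\rm start}|).
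\]
We have $\cos\vartheta_k+2\beta\sum_{l<k}\sin(\vartheta_k-\vartheta_l)=1+O(h)$. Applying Gr\"onwall's inequality to $(|\Delta Y_k|-|\Delta a_{\rm start}|)_+$ gives $|\Delta Y_k|\le(1+Ch)|\Delta a_{\rm start}|+C\fM$. At angle $\varpi/2$ the cosine vanishes, and $2\beta\sum_l\cos\vartheta_l=1+O(h)$. Keeping the factor $\delta$ from \eqref{eq:lip} proves the second claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:couple}}

There are $L^2q\le e^{L/2}$ steps in all. We reveal each new momentum before the step which precedes it, and regard a momentum of norm above $R$ as a failure of goodness. This has probability at most $e^{-4d}$.

\emph{Part (b).} By Theorem~\ref{thm:inv}, the law before each step is at most $e^{t_*}\Pi$. By Lemma~\ref{lem:good} with $t=t_*$, it gives mass $O(e^{-2t_*})$ to configurations which are not good. Initially, $z$ has its stationary conditional law given $(Y,p)$. By \eqref{eq:MP}, a good initial configuration is therefore settled with probability at least $1-e^{-3L}$. Now apply Lemma~\ref{lem:step}(ii) and a union bound.

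\emph{Part (a) for $t\le t_*$.} The first copy follows $K_\omega$ from $\mu$. The second starts independently from $\hp$ and uses the same $\omega$, with three changes.
\begin{itemize}
\item It dies at any configuration which is not good.
\item Its initial $x$ is redrawn, given $a$, until it is settled.
\item A step which dies or ends unsettled is repeated with fresh randomness until neither happens. The momenta are never redrawn.
\end{itemize}
Each conditioning multiplies the law by at most $(1-2e^{-3L})^{-1}$. So the second copy always has law at most $2\Pi$, while the first has law at most $e^t\Pi$.

Consider a trajectory, for as long as both copies are alive and good, and let $r=\max_kr_k$. Call a step \emph{exceptional} if the first copy starts it unsettled, if the second copy repeats it, or if the bound in Lemma~\ref{lem:step}(iii) fails. Charge an unsettled start to the preceding step. Apart from at most one, the exceptional steps are then counted by events with conditional probabilities $\mathsf p_k\lesssim hr_k+e^{-3L}$. The process $\exp\sum_k(1_k-2\mathsf p_k)$, formed from their indicators, is a supermartingale. So there are $\tO(r+t)$ exceptional steps, except with probability $e^{-3t}$. On these steps $|\Delta\cE_k|\lesssim\sigma$. Since $q\asymp1/h$ and $h\le\sigma$,
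\[
 \sum_k|\Delta\cE_k|^2\lesssim hr^2+\sigma^2(r^2+t)+\sigma^2(r+t)\lesssim\sigma(r^2+t).
\]
Next,
\[
 |\fM_k|^2=|\fM_{k-1}|^2+|\Delta\cE_k|^2+2\ip{\operatorname{Re}(e^{-\mathrm i\vartheta_k}\fM_{k-1})}{\Delta\cE_k}.
\]
The first vector in the inner product is known before step $k$. Apply Lemma~\ref{lem:step}(i) in its direction to each copy; the conditioning at most doubles the failure probability for the second. The inner products then sum to $\tO(\fM q\eta\sqrt t)=\tO(\fM h\sqrt t)$. It follows that $\fM\lesssim\sqrt\sigma\,(r+\sqrt t)$. By the first claim of Lemma~\ref{lem:traj}, $\fM\lesssim\sqrt\sigma\,(|\Delta a_{\rm start}|+\sqrt t)$. By the second,
\begin{equation}\label{eq:contr}
 |\Delta a_{\rm end}|\le\Bigl(1-\frac1{2\kappa}\Bigr)|\Delta a_{\rm start}|+\tO(\sqrt{\sigma t}).
\end{equation}
The initial distance is $\tO(\sqrt d)$. After $L^2$ trajectories the distance is therefore $\tO(\sqrt{\sigma t})$, and so at most $\sqrt t/L^2$. The excluded events, including failures of goodness, have total probability at most $Ce^{L/2}e^{-2t}\le e^{-t}$.

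\emph{Part (c).} Take $\mu=\hp$ and $t=2L$ above. By the proof of (b), the first copy survives and none of the three changes takes effect, except with probability $2e^{-2L}$. Finally, $\sqrt{2L}/L^2\le1/L$.

\emph{Part (a) for $t\ge t_*$.} Now let the second copy start from $\hp$, share only the momenta, and skip all checks. Replace its half-turn by the exact flow $\dot u=v$, $\dot v=-u-\nabla f(u)$. This copy never dies, and it is stationary by the proof of Theorem~\ref{thm:inv}. With probability at least $1-e^{-t}$, its variables $Y,P,u,v$ have norm $\tO(\sqrt{d+t})$ at every step. Its errors $e_\varpi=u_\varpi+u$ are then $\tO(\eta\sqrt{d+t})$. Those of the first copy are $\tO(\sigma)$ on survival.

Apply Lemma~\ref{lem:traj} to \eqref{eq:P}, with force $G$. The triangle inequality gives
\[
 \fM\lesssim q\bigl(\sigma+\eta\sqrt{d+t}\bigr)\lesssim\sigma/h+h\sqrt t\lesssim\sqrt{\sigma t},
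\]
because $\sigma/h=\sqrt{\sigma t_*}$. Thus \eqref{eq:contr} holds again. The initial distance is $\tO(\sqrt{d+t})$, and we conclude as before.

\emph{Part (d).} Start from $a=0$. Run the $L^2$ trajectories for $(a,b)$ alone, using \eqref{eq:P} with $e_\varpi=0$ and no checks. Replace the result by $0$ if its norm exceeds $d$. The preceding comparison applies with $t=t_*$. \qed

\end{document}
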